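\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, enumerate}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Ss}{{\mathbb S}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Isolated singularities on cones]{Isolated singularities of the critical semilinear equation on cones with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider positive solutions of
\[
-\Delta u=u^{\frac{n+2}{n-2}}
\]
near the vertex of an $n$-dimensional cone with nonnegative Ricci curvature, $n\geq3$. The cone may have a convex boundary, on which the Neumann condition is imposed. With no assumption on the growth of $u$ and no symmetry of the cone, we prove that either $u$ has a finite limit at the vertex or
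\[
u=(1+O(r))\,u_F(r)\quad\text{as }r\to0,
\]
where $u_F$ is a radial Fowler solution. This extends the Caffarelli--Gidas--Spruck theorem to Ricci-flat cones and to smooth convex cones. A weighted version applies to the Caffarelli--Kohn--Nirenberg equation in part of the range $a<0$. In the proof, reflections are replaced by a maximum principle for pairs of points.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq3$, and let $(M,h)$ be a smooth, compact, connected Riemannian manifold of dimension $n-1$. Its boundary is assumed to be empty or convex, in the sense that the second fundamental form is nonnegative. We give $\C=(0,\infty)\times M$ the cone metric $dr^2+r^2h$, and we write $\p\C=(0,\infty)\times\p M$ and $\C_R=\{0<r\leq R\}$. For a real number $N\geq n$, set
\[
L=\p_r^2+\frac{N-1}{r}\p_r+\frac1{r^2}\Delta_h,\qquad q=\frac{N+2}{N-2},\qquad \omega=\frac{N-2}{2}.
\]
Thus $L$ is the Laplacian of the cone when $N=n$. Our subject is the behavior at the vertex $r=0$ of the positive solutions of
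\begin{equation}\label{eq:main}
-Lu=u^q\quad\text{in }\{0<r<1\},\qquad \p_\nu u=0\quad\text{on }\p\C,
\end{equation}
under the hypothesis
\begin{equation}\label{eq:hyp}
\Ric_h\geq(N-2)h\quad\text{and}\quad\diam M<\pi.
\end{equation}
Solutions are of class $C^2$ up to $\p\C$, and are called {\it singular} if they are unbounded near the vertex. A {\it Fowler solution} is a function $u_F(r)=r^{-\omega}v_F(-\log r)$, where $v_F$ is a positive periodic (possibly constant) solution of
\begin{equation}\label{eq:ode}
v''-\omega^2v+v^q=0.
\end{equation}

When $\C=\R^n\setminus\{0\}$ and $N=n$, Caffarelli, Gidas and Spruck \cite{CGS} proved that every singular solution is asymptotic to a Fowler solution. Fowler solutions solve \eqref{eq:main} on every cone, so one may ask whether they still account for all singularities when the cone has no reflections. We show that they do under \eqref{eq:hyp}.

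\begin{theorem}\label{th1}
Suppose that \eqref{eq:hyp} holds. Every positive solution $u$ of \eqref{eq:main} has exactly one of the following properties:
\begin{enumerate}[(i)]
\item $u$ has a finite positive limit at the vertex;
\item there is a Fowler solution $u_F$ such that
\begin{equation}\label{eq:fowler}
u(r,\theta)=(1+O(r))\,u_F(r)\quad\text{as }r\to0,\text{ uniformly in }\theta\in M.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:global}
Suppose that \eqref{eq:hyp} holds. A positive singular solution of $-Lu=u^q$ in the whole cone $\C$, with $\p_\nu u=0$ on $\p\C$, is a Fowler solution.
\end{corollary}

For $N=n$, the first condition in \eqref{eq:hyp} says that $\C$ has nonnegative Ricci curvature. Two cases deserve mention. If $M$ is closed and $\Ric_h=(n-2)h$, then \eqref{eq:main} is the Yamabe equation on a Ricci-flat cone. If $M$ is a convex domain of $\Ss^{n-1}$, then \eqref{eq:main} is the critical Neumann problem in a convex cone of $\R^n$. In these cases the condition on the diameter excludes only the round sphere \cite{Ch} and the hemisphere, where the conclusion is that of \cite{CGS}. For $N>n$ it follows from the Ricci bound by Myers' theorem.

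Allowing $N>n$ brings in the Caffarelli--Kohn--Nirenberg equation.

\begin{corollary}\label{cor:ckn}
Let $a<\frac{n-2}2$ and $a\leq b<a+1$, with $(a,b)\neq(0,0)$. Put $N=\frac{n}{1+a-b}$, $q=\frac{N+2}{N-2}$ and $\kappa=\frac{n-2-2a}{N-2}$, and assume that
\begin{equation}\label{eq:ckn-range}
\kappa^2\leq\frac{n-2}{N-2}.
\end{equation}
If $w\in C^2(B_1\setminus\{0\})$ is a positive solution of
\[
-\operatorname{div}(|x|^{-2a}\nabla w)=|x|^{-b(q+1)}w^q\quad\text{in }B_1\setminus\{0\}\subset\R^n,
\]
then either $w$ has a finite limit at the origin, or $w(x)=(1+O(|x|^\kappa))\,\kappa^\omega u_F(|x|^\kappa)$ for a Fowler solution $u_F$.
\end{corollary}

Condition \eqref{eq:ckn-range} holds whenever $a\geq0$, a range studied with moving planes in \cite{HLW}. It also holds for each $a<0$ when $b$ is close enough to $a+1$. For solutions of finite energy, the sharp symmetry condition is $\kappa^2\leq\frac{n-1}{N-1}$, by Felli and Schneider \cite{FS} and Dolbeault, Esteban and Loss \cite{DEL}. We do not reach this threshold, and we leave open the behavior of singular solutions between the two curves.

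Some hypothesis on $M$ is necessary. Suppose that the first nonzero (Neumann) eigenvalue of $M$ is less than $N-2=(q-1)\omega^2$. The quotient $\int_M(|\nabla\varphi|^2+\omega^2\varphi^2)/\|\varphi\|_{q+1}^2$ has a positive minimizer $\varphi$, because $q$ is subcritical on $M$, and the second variation shows that $\varphi$ is not constant. A multiple of $r^{-\omega}\varphi(\theta)$ then solves \eqref{eq:main} and violates \eqref{eq:fowler}.

The theorem of \cite{CGS} has been extended in many directions. Refined asymptotics were found in \cite{KMPS}, and wider classes of nonlinearities were treated in \cite{CLi, DY}. There are versions for fully nonlinear equations \cite{YLi} and, recently, for the polyharmonic operator \cite{Ko}, the boundary Yamabe equation \cite{JLX} and the $p$-Laplacian \cite{Ya}. For the Yamabe equation of a smooth metric, Han, Jiang, Wang, Xiong and Zhang \cite{H1,H2} proved that the theorem holds for $n\leq29$ and fails for $n\geq30$. In all these works the model at the singular point is Euclidean. On cones, the closest results we know concern finite energy solutions or minimizers: see \cite{LPT,CFR} for convex cones and \cite{Pe,DEL} for closed $M$. The obstacles to moving planes in cones are discussed in \cite{CPP}. For noncritical powers, a strictly monotone energy reduces the problem to an equation on $M$, as in \cite{BV}. At the critical exponent this energy is constant. To our knowledge, Theorem \ref{th1} was open for general Ricci-flat cones and convex cones, as was Corollary \ref{cor:ckn} for $a<0$.

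Our plan is that of Ghergu, Kim and Shahgholian \cite{GKS}, who built on \cite{CGS} to treat $-\Delta u=u^\alpha|\log u|^\beta$. Once $u=(1+O(r))\bar u$ is known for the angular mean $\bar u$, the equation for $\bar u$ gives the optimal upper bound. In Emden--Fowler variables, the problem then becomes an ordinary differential equation with exponentially small errors. In \cite{GKS} the asymptotic symmetry is taken from \cite{CGS}. Here it has to be proved, and this is the main part of the paper (Theorem \ref{th:sym}).

We start from the method of moving spheres \cite{LZ,YLi}. The first observation is that the position of a sphere at which this method stops can be written in terms of two points $x,y$, their distance, and the ratio $u(x)/u(y)$. These quantities make sense on any cone. The second is that the resulting function of $(x,y)$ obeys a maximum principle under a lower Ricci bound. To see this we differentiate along the mirror coupling of Kendall \cite{Ke} and Cranston \cite{Cr}, as in the two-point arguments of \cite{IL,AC}, but we let the two points move at different speeds, dictated by the conformal factor.

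In what follows, $C$ and $c$ denote positive constants that may depend on the solution and may vary between occurrences. The same applies to the constants implicit in $O(\cdot)$. Hypothesis \eqref{eq:hyp} is always in force.

\section{Asymptotic Radial Symmetry around the Vertex}\label{section:sym}

A bar will denote the mean over $M$, so that
\[
\bar u(r)=\frac1{|M|}\int_Mu(r,\theta)\,d\theta.
\]
The symmetry result holds for a general nonlinearity.

\begin{theorem}\label{th:sym}
Let $u$ be a positive solution of
\begin{equation}\label{eq:g}
-Lu=g(u)\quad\text{in }\C_R,\qquad\p_\nu u=0\quad\text{on }\p\C,
\end{equation}
where $g:(0,\infty)\to(0,\infty)$ is continuous and
\begin{enumerate}[(i)]
\item $k(z)=z^{-q}g(z)$ is nonincreasing;
\item $g(z)\geq cz^{\frac N{N-2}}$ for large $z$.
\end{enumerate}
Then, for all small $r$,
\begin{equation}\label{eq:sym}
u(r,\theta)=(1+O(r))\,\bar u(r)\quad\text{and}\quad|\nabla u|\leq\frac{N-2}{r}\,u.
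\end{equation}
\end{theorem}

For the rest of this section, $u$ and $g$ are as in Theorem \ref{th:sym}, and $u_R=\min_{r=R}u$.

\begin{lemma}\label{lem:basic}
We have $u\geq u_R$ in $\C_R$, and
\begin{equation}\label{eq:flux}
-r^{N-1}\bar u'(r)\geq\int_0^r\tau^{N-1}\,\overline{g(u)}(\tau)\,d\tau\quad\text{for }0<r\leq R.
\end{equation}
In particular, $\bar u$ is decreasing and $g(u)$ is integrable on $\C_R$ for the measure $r^{N-1}dr\,d\theta$.
\end{lemma}

\begin{proof}
For $\delta>0$, the function $u+\delta r^{2-N}$ is $L$-superharmonic, satisfies the Neumann condition, and tends to infinity at the vertex. By the strong maximum principle and Hopf's lemma, its minimum is attained on $\{r=R\}$. Letting $\delta\to0$ gives $u\geq u_R$.

Averaging \eqref{eq:g} gives $(r^{N-1}\bar u')'=-r^{N-1}\overline{g(u)}<0$. If $\bar u'$ were positive somewhere, we would have $\bar u'\geq cr^{1-N}$ for small $r$, and $\bar u$ would become negative. Hence $\bar u'\leq0$, and \eqref{eq:flux} follows by integration.
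\end{proof}

We record the geometry that will be needed. Since $\p M$ is convex, any two points of $M$ are joined by a minimizing geodesic, which avoids $\p M$ if its endpoints do (see \cite{BGS}). Since $\diam M<\pi$, the distance between $x=(r_1,\theta_1)$ and $y=(r_2,\theta_2)$ is given by
\[
d^2=r_1^2+r_2^2-2r_1r_2\cos d_M(\theta_1,\theta_2).
\]
It is realized by a segment in the flat sector over such a geodesic, and this segment avoids the vertex. In particular, $|r_1-r_2|\leq d\leq r_1+r_2$. If $x\neq y$ and one of the two points lies on $\p\C$, then moving that point along the inner normal does not increase $d$ to first order. This follows from the first variation formula, because the segment leaves that point in an inward or tangential direction. Finally,
\begin{equation}\label{eq:cone}
\nabla^2r^2=2\,\mathrm{Id},\qquad Lr^2=2N,\qquad\Ric_\C=\Ric_h-(n-2)h\geq(N-n)h.
\end{equation}

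Given $x\neq y$ and a number $\sigma=e^s>0$, define
\[
A=\frac{\sigma-\sigma^{-1}}{d},\qquad B=\frac{\sigma r_1^2-\sigma^{-1}r_2^2}{d}.
\]
For $\rho>0$, let $p_\rho=\rho-r^2/\rho$ and
\[
\Phi_\rho=\rho A-\frac B\rho=\frac{\sigma p_\rho(x)-\sigma^{-1}p_\rho(y)}{d}.
\]
For fixed radii $0<\alpha<\beta$ we write
\[
F_1=-\Phi_\alpha,\qquad F_2=\Phi_\beta.
\]
A dot will denote the derivative in $s$ with $x$ and $y$ fixed.

Although we do not use it, the Euclidean meaning of these quantities explains the proof. Let $\sigma^{n-2}=u(x)/u(y)>1$. There is a unique sphere $\p B_\lambda(x_*)$ whose inversion exchanges $x$ and $y$ and whose Kelvin transform leaves the value $u(y)$ unchanged. It satisfies $\lambda=1/A$ and $|x_*|^2-\lambda^2=B/A$. The inequalities $F_1>2$ and $F_2>2$ say that the closed ball it bounds lies in the annulus $\{\alpha<r<\beta\}$.

\begin{lemma}\label{lem:alg}
If $F_1>2$ and $F_2>2$, then
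\begin{gather}
A>\frac2{\beta-\alpha},\qquad0<B<\beta^2A,\qquad\sigma>\max\Big\{1,\frac{r_2}{r_1}\Big\},\qquad\alpha<r_1<\beta,\label{eq:alg1}\\
\dot F_1>0,\qquad\dot F_2>0,\qquad\frac{\dot F_1}\beta+\frac{\dot F_2}\alpha\geq\Big(\frac\beta\alpha-\frac\alpha\beta\Big)\frac2d.\label{eq:alg2}
\end{gather}
\end{lemma}

\begin{proof}
The identity
\begin{equation}\label{eq:FA}
\frac{F_1}\beta+\frac{F_2}\alpha=\Big(\frac\beta\alpha-\frac\alpha\beta\Big)A
\end{equation}
gives the bound on $A$. Next, $B=\alpha F_1+\alpha^2A>0$ and $B=\beta^2A-\beta F_2<\beta^2A$. The positivity of $A$ and $B$ is the stated bound on $\sigma$. It also shows that $\Phi_\rho$ is increasing in $\rho$, so $|\Phi_\rho|\leq2$ implies $\alpha<\rho<\beta$. This applies to $\rho=r_1$, because
\[
|\Phi_{r_1}|=\frac{|r_2^2-r_1^2|}{\sigma r_1d}\leq\frac{r_1+r_2}{\sigma r_1}<2.
\]

Since $\dot A,\dot B>0$, the function $\dot\Phi_\rho=\rho\dot A-\dot B/\rho$ is increasing in $\rho$ and has a unique zero $\rho_*$. For every $\rho$,
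\[
\dot\Phi_\rho^2-\Phi_\rho^2=\frac{4p_\rho(x)p_\rho(y)}{d^2}=\frac4{d^2}\Big[\Big(\rho-\frac{r_1r_2}\rho\Big)^2-(r_1-r_2)^2\Big]\geq-4.
\]
Thus $|\Phi_{\rho_*}|\leq2$, so $\alpha<\rho_*<\beta$ and $\dot\Phi_\alpha<0<\dot\Phi_\beta$. The last inequality in \eqref{eq:alg2} follows by differentiating \eqref{eq:FA}, as $\dot A\geq2/d$.
\end{proof}

Now fix distinct points $x,y\in\C\setminus\p\C$ and a number $\mu>0$. Let $\gamma:[0,d]\to\C$ be a minimizing unit speed geodesic from $x$ to $y$, and let $e_1=\gamma',e_2,\dots,e_n$ be a parallel orthonormal frame along it. Consider the tangent vectors to $\C\times\C$ at $(x,y)$ given by
\[
X_1=(e_1,-\mu e_1),\qquad X_i=(e_i,\mu e_i)\quad\text{for }i\geq2.
\]
For a function $\phi$ of two points, define at $(x,y)$
\[
\mathcal L\phi=\sum_{i=1}^n\nabla^2\phi(X_i,X_i)+(N-n)\big(\langle\nabla\log r,\nabla_x\phi\rangle+\mu^2\langle\nabla\log r,\nabla_y\phi\rangle\big).
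\]
This operator acts as $L$ on functions of the first point and as $\mu^2L$ on functions of the second. The next lemma is a form of the usual second variation estimate. It is the only place where the curvature bound enters.

\begin{lemma}\label{lem:dist}
Near $(x,y)$ there is a smooth function $\ell\geq d$ such that, at $(x,y)$,
\[
\ell=d,\qquad\nabla_x\ell=-e_1,\qquad\nabla_y\ell=e_1,\qquad\mathcal L\ell\leq\frac{(N-1)(\mu-1)^2}{d}.
\]
\end{lemma}

\begin{proof}
Extend small vectors $\xi\in T_x\C$ and $\tilde\xi\in T_y\C$ to parallel fields along $\gamma$. Let $\ell(\exp_x\xi,\exp_y\tilde\xi)$ be the length of the curve
\[
\tau\mapsto\exp_{\gamma(\tau)}\big((1-\tau/d)\xi+(\tau/d)\tilde\xi\big),\qquad0\leq\tau\leq d.
\]
All the assertions but the last are immediate, and $\nabla^2\ell(X_1,X_1)=0$.

Put $\varphi(\tau)=1+(\mu-1)\tau/d$ and $W(\tau)=\log r(\gamma(\tau))$. The second variation formula for the fields $\varphi e_i$, $i\geq2$, gives
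\[
\mathcal L\ell=\int_0^d\Big((n-1)\varphi'^2-\varphi^2\Ric_\C(\gamma',\gamma')+(N-n)(\varphi^2W')'\Big)d\tau.
\]
We have $(\varphi^2W')'\leq\varphi^2(W''+W'^2)+\varphi'^2$, and $W''+W'^2=h(\gamma',\gamma')$ by \eqref{eq:cone}. The Ricci bound in \eqref{eq:cone} therefore shows that the integrand is at most $(N-1)\varphi'^2$.
\end{proof}

The following lemma takes the place of moving spheres.

\begin{lemma}\label{lem:key}
Let $0<\alpha<\beta<R$, and assume that
\begin{equation}\label{eq:bdry}
\Big(\frac{u(x)}{u_R}\Big)^{\frac1{N-2}}\leq\max\Big\{\frac R{r(x)},\frac{2(R-\beta)}{\beta-\alpha}\Big\}\quad\text{whenever }\alpha\leq r(x)\leq\beta.
\end{equation}
Then, with $\sigma=(u(x)/u(y))^{\frac1{N-2}}$, we have $\min\{F_1,F_2\}\leq2$ for all distinct $x,y\in\C_R$.
\end{lemma}

\begin{proof}
Suppose that $F_1>2$ and $F_2>2$ at some pair $(x_0,y_0)$. We shall use a large parameter $K$ and a parameter $\e>0$ that is small in terms of $K$. In particular, $\e e^{2KR}\leq1$. The constants $C$ and $c$ will be independent of $K$ and $\e$.

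\smallskip
\noindent{\it Step 1: a perturbed maximum.} Set
\[
\tilde u=u+\e^2r^{-\omega},\qquad f=\omega^{-1}\log u,\qquad\tilde f=\omega^{-1}\log\tilde u.
\]
From now on, $A$, $B$ and $F_j$ are computed with
\[
s=\tfrac12\big(f(x)-\tilde f(y)\big),\quad\text{that is,}\quad\sigma=\big(u(x)/\tilde u(y)\big)^{\frac1{N-2}}.
\]
Let $\Omega$ be the set of pairs of distinct points of $\C_R$ at which $F_1>2$ and $F_2>2$. It contains $(x_0,y_0)$ when $\e$ is small.

On $\Omega$ we have $\alpha<r_1<\beta$ by Lemma \ref{lem:alg}. Moreover, $\tilde u\geq u\geq u_R$, and $u$ is Lipschitz near $\{\alpha\leq r\leq\beta\}$. Together with \eqref{eq:alg1}, these facts give
\begin{equation}\label{eq:bounds}
1<\sigma\leq C,\qquad\sigma-1\leq Cd,\qquad F_j\leq C\quad\text{on }\Omega.
\end{equation}
No pair in $\Omega$ has $r_2=R$. Indeed, such a pair would satisfy both $\sigma>R/r_1$ and $\sigma>Ad>2(R-\beta)/(\beta-\alpha)$, contrary to \eqref{eq:bdry}.

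Choose a smooth function $\psi_0$ on $M$ whose outer normal derivative on $\p M$ is $1$ (take $\psi_0=0$ if $\p M$ is empty), and put $\psi=r^2\psi_0$. Then $\psi$, $\nabla\psi$ and $L\psi$ are bounded on $\C_R$. On $\Omega$, define
\[
\Psi=\sum_{j=1}^2\log(F_j-2)+\e\chi(d)-\e^2\big(\psi(x)+\psi(y)\big),\qquad\chi(d)=-\int_d^{2R}\frac{e^{K\tau}}\tau\,d\tau.
\]
Here $\chi\leq0$, and $\chi(d)\to-\infty$ as $d\to0$. Also, $r_2$ is bounded away from zero on $\Omega$, by a constant depending on $\e$, since $\tilde u(y)<u(x)\leq C$. Hence $\Psi$ attains its maximum at some $(x,y)\in\Omega$. For small $\e$ we have $\Psi(x,y)\geq\Psi(x_0,y_0)\geq-C$, so that
\begin{equation}\label{eq:Fc}
c\leq F_j-2\leq C\quad\text{at }(x,y).
\end{equation}
Write $\eta=\e\chi'(d)=\e e^{Kd}/d$. Since $d\leq2R$,
\begin{equation}\label{eq:eta}
\eta d\leq\e e^{2KR}\leq1,\qquad\e^2\leq2R\,\e\eta,\qquad\e\chi''(d)=\Big(K-\frac1d\Big)\eta.
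\end{equation}

If $d$ is regarded as an independent variable in the formula for $\Psi$, then
\[
\frac{\p\Psi}{\p d}=-\frac1d\sum_j\frac{F_j}{F_j-2}+\eta\leq-\frac1d<0.
\]
This has two consequences. First, neither $x$ nor $y$ lies on $\p\C$. Otherwise we could move that point along the inner normal. To first order, this leaves $s$, $r_1$ and $r_2$ unchanged, does not increase $d$, and strictly decreases $\psi$. Thus it would increase $\Psi$.

Second, take $\mu=\sigma(x,y)^2$, and let $X_i$, $\mathcal L$ and $\ell$ be as in Lemma \ref{lem:dist}. Replacing $d$ by $\ell$ in $F_j$ and $\Psi$ can only decrease $\Psi$ near $(x,y)$, and does not change its value there. We make this replacement and keep the same notation. Now $\Psi$ is a $C^2$ function with an interior local maximum at $(x,y)$. Therefore $X_i\Psi=0$ and $\G\Psi\leq0$, where
\[
\G\phi=\mathcal L\phi+2\omega\big(\langle\nabla f(x),\nabla_x\phi\rangle+\mu^2\langle\nabla\tilde f(y),\nabla_y\phi\rangle\big).
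\]
All the computations below are made at $(x,y)$. The number $\mu$ is a constant and is not differentiated.

\smallskip
\noindent{\it Step 2: first derivatives.} Let $f_i=X_i[f(x)]$ and $\tilde f_i=X_i[\tilde f(y)]$, and put
\[
m_i=f_i+\tilde f_i,\qquad\zeta_i=X_is+\delta_{i1}\frac{\mu-1}d.
\]
Note that $X_is=\frac12(f_i-\tilde f_i)$ and $X_i\ell=-(1+\mu)\delta_{i1}$.

Let $F$ be either $F_1$ or $F_2$. Then $F=U/\ell$, where
\[
U=\sigma p(x)-\sigma^{-1}p(y),\qquad\dot U=\sigma p(x)+\sigma^{-1}p(y)=d\dot F>0,
\]
and $p=c_0+c_1r^2$ is $-p_\alpha$ or $p_\beta$. Because $\nabla^2p=2c_1\mathrm{Id}$, the function $p\circ\gamma$ is quadratic, and $\pi_i:=e_ip$ is constant along $\gamma$ for $i\geq2$. Setting $\pi_1=-c_1d$ and $\pi_0=(p(y)-p(x))/d$, we obtain
\begin{equation}\label{eq:Xp}
X_i[p(x)]=\pi_i+\delta_{i1}\pi_0,\qquad X_i[p(y)]=\mu(\pi_i-\delta_{i1}\pi_0).
\end{equation}
A direct calculation gives
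\begin{equation}\label{eq:pi0}
2\sigma\pi_0=\frac{\mu-1}d\,\dot U-(\mu+1)F.
\end{equation}
Consequently $X_iU=\dot UX_is+2\sigma\pi_0\delta_{i1}=\dot U\zeta_i+FX_i\ell$, which means that
\begin{equation}\label{eq:XF}
X_iF=\dot F\zeta_i.
\end{equation}

Put $S=\sum_j\dot F_j/(F_j-2)$. By \eqref{eq:alg2} and \eqref{eq:Fc}, both terms are positive and $S\geq c/d$. The equations $X_i\Psi=0$ read
\begin{equation}\label{eq:first}
S\zeta_i=(1+\mu)\eta\,\delta_{i1}+O(\e^2).
\end{equation}
In view of \eqref{eq:eta}, they give
\begin{equation}\label{eq:zeta}
S|\zeta|\leq C\eta,\qquad|\zeta|\leq C\eta d\leq C.
\end{equation}
By \eqref{eq:bounds}, the $X_is$ are then bounded. So are the $f_i$, because $\alpha<r_1<\beta$. It follows that
\begin{equation}\label{eq:m}
|m|+|\nabla\tilde f(y)|\leq C.
\end{equation}

\smallskip
\noindent{\it Step 3: second derivatives.} Let $k_1=k(u(x))\leq k(u_R)$. Since $u(y)<\tilde u(y)<u(x)\leq C$, condition (i) gives $k(u(y))\geq k_1$. Using $Lr^{-\omega}=-\omega^2r^{-\omega-2}$, we find at $y$ that
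\[
-L\tilde u\geq k_1u^q+\e^2\omega^2r^{-\omega-2}\geq k_1\tilde u^q+\e^2r^{-\omega-2}(\omega^2-Cr^2)\geq k_1\tilde u^q-C\e^2.
\]
As $\omega(q-1)=2$, this yields
\[
Lf+\omega|\nabla f|^2=-\frac{k_1}\omega e^{2f}\quad\text{at }x,\qquad
L\tilde f+\omega|\nabla\tilde f|^2\leq-\frac{k_1}\omega e^{2\tilde f}+C\e^2\quad\text{at }y.
\]
Our choice of $\mu$ gives $\mu^2e^{2\tilde f(y)}=e^{2f(x)}$, so the nonlinear terms cancel in $\G s$. Hence
\begin{equation}\label{eq:Gs}
\G s\geq\frac\omega2\sum_i(f_i^2-\tilde f_i^2)-C\e^2=\omega\,m\cdot\zeta-\omega\frac{\mu-1}d\,m_1-C\e^2.
\end{equation}

Next, $\G\ell=\mathcal L\ell-2\omega(f_1+\mu\tilde f_1)$, and
\[
f_1+\mu\tilde f_1=\frac{\mu+1}2m_1-(\mu-1)\zeta_1+\frac{(\mu-1)^2}d.
\]
Since $N-1-2\omega=1$, Lemma \ref{lem:dist} shows that $\G\ell=E-D$, where $D\geq0$ and
\begin{equation}\label{eq:E}
E=\frac{(\mu-1)^2}d-\omega(\mu+1)m_1+2\omega(\mu-1)\zeta_1.
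\end{equation}
By \eqref{eq:bounds}, \eqref{eq:zeta} and \eqref{eq:m}, we have $|E|\leq C$.

We turn to $U$. The product rule, \eqref{eq:Xp} and $Lp=2Nc_1$ give
\begin{align*}
\G U={}&\dot U\,\G s+U\sum_i(X_is)^2+4\sigma\sum_i\pi_iX_is+2Nc_1\sigma(1-\mu)\\
&+2\omega\sigma\Big(2\sum_i\pi_iX_is+\pi_0m_1\Big),
\end{align*}
where the sums run over $1\leq i\leq n$. Because $4+4\omega=2N$ and $c_1=-\pi_1/d$, this simplifies to
\[
\G U=\dot U\,\G s+U\sum_i(X_is)^2+2\omega\sigma\pi_0m_1+2N\sigma\sum_i\pi_i\zeta_i.
\]
By \eqref{eq:pi0} and \eqref{eq:Gs}, the first and third terms together are at least
\[
-\omega(\mu+1)Fm_1+\omega\dot U\,m\cdot\zeta-C\e^2.
\]
The second term equals
\[
F\frac{(\mu-1)^2}d-2F(\mu-1)\zeta_1+U|\zeta|^2,
\]
and $U>0$. The coefficients of $\zeta$ in these expressions are bounded. Comparing with \eqref{eq:E}, we conclude that
\[
\G U\geq FE-C|\zeta|-C\e^2.
\]
On the other hand, $U=F\ell$ and \eqref{eq:XF} give $\G U=d\,\G F+F\G\ell-2(1+\mu)\dot F\zeta_1$. Therefore
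\begin{equation}\label{eq:GF}
\G F\geq\frac{FD}d+\frac{2(1+\mu)}d\,\dot F\zeta_1-\frac Cd\big(|\zeta|+\e^2\big).
\end{equation}

\smallskip
\noindent{\it Step 4: conclusion.} By the chain rule and \eqref{eq:XF},
\begin{align*}
\G\Psi={}&\sum_j\frac{\G F_j}{F_j-2}-\sum_j\frac{\dot F_j^2|\zeta|^2}{(F_j-2)^2}+\eta\,\G\ell+\e\chi''(d)(1+\mu)^2\\
&-\e^2\G\big(\psi(x)+\psi(y)\big).
\end{align*}
The last term is $O(\e^2)$ by \eqref{eq:m}. Using \eqref{eq:Fc}, \eqref{eq:eta} and \eqref{eq:GF}, we get
\begin{align*}
\G\Psi\geq{}&\Big(\frac2d-\eta\Big)D+\frac{2(1+\mu)}dS\zeta_1+(1+\mu)^2\Big(K-\frac1d\Big)\eta\\
&+\eta E-S^2|\zeta|^2-\frac Cd\big(|\zeta|+\e^2\big).
\end{align*}
The first term is nonnegative. We insert \eqref{eq:first} and \eqref{eq:zeta}, and then use \eqref{eq:eta} and $\mu>1$, to obtain
\begin{align*}
\G\Psi&\geq(1+\mu)^2\Big(K+\frac1d\Big)\eta-C\Big(\eta+\eta^2+\frac{\e\eta}d\Big)\\
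&\geq\eta\Big(4K-C_0+\frac{4-C_0\,\e e^{2KR}}d\Big),
\end{align*}
with $C_0$ independent of $K$ and $\e$. If we take $K=C_0$ and then $\e$ small, the right-hand side is positive. This contradicts $\G\Psi\leq0$.
\end{proof}

\begin{corollary}\label{cor:est}
If \eqref{eq:bdry} holds, then
\begin{equation}\label{eq:grad}
|\nabla\log u|\leq\frac{N-2}{\min\{r-\alpha,\beta-r\}}\quad\text{for }\alpha<r<\beta.
\end{equation}
If $\beta<R$ and $r^{N-2}u\leq R^{N-2}u_R$ on $\C_\beta$, then \eqref{eq:grad} holds with $\alpha=0$, and
\begin{equation}\label{eq:osc}
\Big(\frac{\max_Mu(r,\cdot)}{\min_Mu(r,\cdot)}\Big)^{\frac1{N-2}}\leq1+\frac{4\beta r}{\beta^2-r^2}\quad\text{for }0<r<\beta.
\end{equation}
\end{corollary}

\begin{proof}
Let $f=\omega^{-1}\log u$. Suppose that $|\nabla f|\min\{r-\alpha,\beta-r\}>2$ at a point $x$, which by continuity we may take off $\p\C$. Let $y\to x$ along the geodesic with initial direction $e=-\nabla f/|\nabla f|$. Then $\Phi_\rho\to|\nabla f|\,p_\rho(x)-ep_\rho(x)$, and $|ep_\rho|\leq2r/\rho$. Hence
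\[
\lim F_1\geq|\nabla f|\frac{r^2-\alpha^2}\alpha-\frac{2r}\alpha>2,\qquad\lim F_2\geq|\nabla f|\frac{\beta^2-r^2}\beta-\frac{2r}\beta>2,
\]
which contradicts Lemma \ref{lem:key}. This proves \eqref{eq:grad}.

Under the second assumption, \eqref{eq:bdry} holds for every $\alpha\in(0,\beta)$, so we may let $\alpha\to0$ in \eqref{eq:grad}. Now let $r_1=r_2=r<\beta$ and $u(x)>u(y)$. Then $F_1=A(r^2-\alpha^2)/\alpha>2$ for small $\alpha$, and Lemma \ref{lem:key} forces $F_2=A(\beta^2-r^2)/\beta\leq2$. Since $\sigma-1\leq Ad\leq2rA$, we arrive at \eqref{eq:osc}.
\end{proof}

It remains to verify the second assumption of Corollary \ref{cor:est}. We use a doubling argument, as in \cite{PQS}.

\begin{lemma}\label{lem:growth}
We have $r^{N-2}\max_Mu(r,\cdot)\to0$ as $r\to0$.
\end{lemma}

\begin{proof}
Let $\Lambda(r)=(\max_Mu(r,\cdot))^{\frac1{N-2}}$, and suppose that $r_j\Lambda(r_j)\geq\delta_0>0$ for a sequence $r_j\to0$. Put $\delta=\frac14\min\{\delta_0,Ru_R^{1/(N-2)}\}$.

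Start at $\rho=r_j$. As long as there is $\rho'$ with $|\rho'-\rho|\leq\delta/\Lambda(\rho)$ and $\Lambda(\rho')>2\Lambda(\rho)$, replace $\rho$ by $\rho'$. The total displacement is at most $2\delta/\Lambda(r_j)\leq r_j/2$. Since $\Lambda$ is bounded on $[r_j/2,3r_j/2]$, the process stops at some $\rho_j$ in this interval. With $\lambda_j=\delta/\Lambda(\rho_j)$, we have $\lambda_j\leq r_j/4\leq\rho_j/2$ and
\[
\Lambda(r)\leq\frac{2\delta}{\lambda_j}\quad\text{for }|r-\rho_j|\leq\lambda_j.
\]
By the choice of $\delta$, condition \eqref{eq:bdry} holds for $\alpha=\rho_j-\lambda_j$ and $\beta=\rho_j+\lambda_j$ once $\beta\leq R/2$.

Let $x_j$ be a maximum point of $u$ on $\{r=\rho_j\}$, and let $B_j$ be the ball of radius $\lambda_j/2$ about $x_j$. By \eqref{eq:grad},
\[
u\geq e^{2-N}u(x_j)=c\lambda_j^{2-N}\quad\text{on }B_j.
\]
By scaling and the compactness of $M$, the measure of $B_j$ with respect to $r^{N-1}dr\,d\theta$ is at least $c\rho_j^{N-n}\lambda_j^n\geq c\lambda_j^N$. Condition (ii) now gives
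\[
\int_{B_j}g(u)\,r^{N-1}dr\,d\theta\geq c
\]
for all large $j$. As $B_j\subset\C_{2r_j}$, this contradicts the integrability in Lemma \ref{lem:basic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sym}]
By Lemma \ref{lem:growth}, there is $\beta<R$ such that $r^{N-2}u\leq R^{N-2}u_R$ on $\C_\beta$. Both estimates in \eqref{eq:sym} follow from Corollary \ref{cor:est} for $r\leq\beta/2$.
\end{proof}

\section{Asymptotic Behavior around a Singular Vertex}

Let $u$ be a positive solution of \eqref{eq:main}. The results of Section \ref{section:sym} apply with $g(z)=z^q$ and any $R<1$. As in \cite{GKS}, we first pass from the equation for the mean to the optimal upper bound.

\begin{lemma}\label{lem:upper}
We have $u=O(r^{-\omega})$ as $r\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:flux}, Jensen's inequality and the monotonicity of $\bar u$, we have $-\bar u'\geq r\bar u^q/N$. Integrating $(\bar u^{1-q})'\geq(q-1)r/N$ gives $\bar u^{1-q}\geq cr^2$, that is, $\bar u\leq Cr^{-\omega}$. The bound for $u$ follows from \eqref{eq:sym}.
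\end{proof}

Put $t=-\log r$ and $v(t,\theta)=r^\omega u(r,\theta)$. Then
\begin{equation}\label{eq:v}
v_{tt}+\Delta_hv-\omega^2v+v^q=0,\qquad\p_\nu v=0\quad\text{on }\p M.
\end{equation}
Multiplying by $v_t$ and integrating over $M$ shows that the Pohozaev invariant
\[
\mathcal P=\frac1{|M|}\int_M\Big(\frac12v_t^2-\frac12|\nabla_hv|^2-\frac{\omega^2}2v^2+\frac{v^{q+1}}{q+1}\Big)d\theta
\]
does not depend on $t$. We shall compare it, as in \cite{CGS,KMPS}, with the energy of \eqref{eq:ode},
\[
H(v,v')=\frac12v'^2-\frac{\omega^2}2v^2+\frac{v^{q+1}}{q+1}.
\]
In the half-plane $\{v>0\}$, the function $H$ has a nondegenerate minimum $H_*<0$ at $(\omega^\omega,0)$. Each level in $(H_*,0)$ is a single periodic orbit. The zero level is a homoclinic orbit, on which $v$ decays like $e^{-\omega|t|}$. Orbits of positive energy reach $v=0$ in finite time.

\begin{lemma}\label{lem:ode}
For large $t$ we have $\bar v\leq C$ and $|\bar v'|\leq C\bar v$. Moreover,
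\begin{align}
\bar v''-\omega^2\bar v+\bar v^q&=O(e^{-2t}),\label{eq:vbar}\\
H(\bar v,\bar v')&=\mathcal P+O(e^{-2t}\bar v^2).\label{eq:HP}
\end{align}
\end{lemma}

\begin{proof}
The first two bounds come from Lemma \ref{lem:upper} and the gradient estimate in \eqref{eq:sym}. They imply that the values of $\bar v$ on $[t-1,t+1]$ are comparable to $\bar v(t)$.

Let $z=v-\bar v$. Then $z=O(e^{-t}\bar v)$ by \eqref{eq:sym}, $z$ satisfies the Neumann condition, and
\[
z_{tt}+\Delta_hz=\omega^2z-\big(v^q-\overline{v^q}\big)=O(e^{-t}\bar v).
\]
Elliptic estimates on $[t-1,t+1]\times M$ give $|z_t|+|\nabla_hz|=O(e^{-t}\bar v)$. We now expand the mean of \eqref{eq:v}, and the integrand of $\mathcal P$, around $\bar v$. The linear terms vanish because $z$ and $z_t$ have mean zero. The remainders are $O(e^{-2t}\bar v^2)$ in \eqref{eq:HP} and $O(e^{-2t})$ in \eqref{eq:vbar}.
\end{proof}

\begin{lemma}\label{lem:limit}
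Either $e^{\omega t}\bar v(t)$ has a finite positive limit as $t\to\infty$, or
\[
\bar v(t)=v_F(t)+O(e^{-t})
\]
for a positive periodic or constant solution $v_F$ of \eqref{eq:ode}.
\end{lemma}

\begin{proof}
Assume first that $\liminf_{t\to\infty}\bar v=0$. Since $|H(\bar v,\bar v')|\leq C\bar v^2$, identity \eqref{eq:HP} gives $\mathcal P=0$, and hence
\begin{equation}\label{eq:logder}
\Big(\frac{\bar v'}{\bar v}\Big)^2=\omega^2-\frac2{q+1}\bar v^{q-1}+O(e^{-2t}).
\end{equation}
There are therefore $T$ and $\delta>0$ such that $|\bar v'|\geq\frac\omega2\bar v$ whenever $t\geq T$ and $\bar v\leq\delta$. Consider the first time after $T$ at which $\bar v=\frac12\min\{\delta,\bar v(T)\}$. At that time $\bar v'<0$, and $\bar v'$ cannot vanish afterwards. Thus $\bar v$ decays exponentially. By \eqref{eq:logder}, $\bar v'/\bar v+\omega$ is integrable at infinity, which gives the first alternative.

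Assume next that $\liminf_{t\to\infty}\bar v>0$. Then $(\bar v,\bar v')$ stays in a compact subset of $\{v>0\}$. By Lemma \ref{lem:ode}, a sequence of translates of $\bar v$ converges to an entire solution of \eqref{eq:ode} that has energy $\mathcal P$ and is bounded away from zero. Hence $H_*\leq\mathcal P<0$.

If $\mathcal P=H_*$, then \eqref{eq:HP} and the nondegeneracy of the minimum give $\bar v=\omega^\omega+O(e^{-t})$.

If $\mathcal P>H_*$, then $(\bar v,\bar v')$ approaches the periodic orbit $\{H=\mathcal P\}$. Near this orbit there are smooth coordinates $(H,\vartheta)$, with $\vartheta\in\R/\mathbb Z$, in which \eqref{eq:ode} reads $H'=0$, $\vartheta'=1/T(H)$. Here $T(H)$ is the period. Along $(\bar v,\bar v')$, \eqref{eq:vbar} and \eqref{eq:HP} give
\[
H=\mathcal P+O(e^{-2t}),\qquad\vartheta'=\frac1{T(\mathcal P)}+O(e^{-2t}).
\]
Thus $\vartheta=\vartheta_0+t/T(\mathcal P)+O(e^{-2t})$ for some $\vartheta_0$. It follows that $\bar v=v_F+O(e^{-2t})$, where $v_F$ is the solution with energy $\mathcal P$ and phase $\vartheta_0$.
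\end{proof}

The results stated in the introduction now follow.

\begin{proof}[Proof of Theorem \ref{th1}]
We have $\bar u=e^{\omega t}\bar v$ and $u=(1+O(r))\bar u$. The first alternative of Lemma \ref{lem:limit} therefore gives (i). The second gives (ii), because $v_F$ is bounded away from zero. The two cases exclude each other, since $u_F\to\infty$ at the vertex.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
By Theorem \ref{th1}, $u\to\infty$ at the vertex. Equation \eqref{eq:v} is invariant under $t\mapsto-t$, so $u^*(r,\theta)=r^{2-N}u(1/r,\theta)$ solves the same problem in $\C$. It satisfies
\[
R^{N-2}\min_{r=R}u^*=\min_{r=1/R}u\to\infty\quad\text{as }R\to\infty.
\]
Fix $\beta>0$. By Lemma \ref{lem:growth}, $r^{N-2}u^*$ is bounded on $\C_\beta$. So the second assumption of Corollary \ref{cor:est} holds for $u^*$ when $R$ is large, and $u^*$ satisfies \eqref{eq:osc}. Letting $\beta\to\infty$ shows that $u^*$, and hence $u$, depends only on $r$.

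Thus $v$ is a positive entire solution of \eqref{eq:ode}. It is not homoclinic, since $u$ is unbounded near the vertex. It is therefore periodic or constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ckn}]
We use the change of variables of \cite{DEL}. Let $M$ be the round sphere of dimension $n-1$ and radius $\kappa$, and put $r=|x|^\kappa$ and $\theta=x/|x|$. Since $n-2-2a=\kappa(N-2)$ and $b(q+1)=n-\kappa N$, we have
\[
\operatorname{div}(|x|^{-2a}\nabla w)=\kappa^2|x|^{-b(q+1)}Lw.
\]
Hence $u=\kappa^{-\omega}w$ solves \eqref{eq:main}. Moreover, $\Ric_h=(n-2)\kappa^{-2}h$, so \eqref{eq:ckn-range} is the Ricci bound in \eqref{eq:hyp}. It also implies $\kappa\leq1$, with equality only if $N=n$ and $a=0$, that is, $(a,b)=(0,0)$. Thus $\diam M=\pi\kappa<\pi$, and Theorem \ref{th1} applies.
\end{proof}

\end{document}
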